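\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainlemma}{Main Lemma}
\newtheorem{conjecture}{Conjecture}
\renewcommand{\theconjecture}{\Alph{conjecture}}

\newcommand{\C}{\mathcal{C}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\St}{\mathrm{St}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Sparsification beyond stability, and first-order obstructions\\ to linear cliquewidth and cliquewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gajarsk\'y, Pilipczuk, and Toru\'nczyk [LICS~'22] conjectured first-order versions of the excluded tree and excluded grid theorems: a graph class of unbounded linear cliquewidth transduces a subdivision of every binary tree, and a class of unbounded cliquewidth transduces a subdivision of every wall. We prove the first conjecture and refute the second. The proof rests on a sparsification theorem that does not assume stability. If a class does not transduce all trees, then its graphs can be translated in first-order logic to and from structures that consist of colors, unary functions, and disjoint unions of linear orders. The counterexample is a class of cographs with long paths attached. It has bounded twin-width and unbounded cliquewidth, yet every weakly sparse class transducible from it has bounded treewidth.
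\end{abstract}

\section{Introduction}

Take the half-graph with vertices $a_1,\ldots,a_n,b_1,\ldots,b_n$, in which $a_ib_j$ is an edge exactly when $i\le j$. This graph is dense, but it has a sparse skeleton that first-order logic can see. By comparing neighborhoods, a formula defines the order $a_1<b_1<a_2<b_2<\cdots$, and hence the path that follows this order. The half-graph can be rebuilt from the path by taking a transitive closure, and this explains why its linear cliquewidth is small. It is natural to ask whether the width of a dense graph is always explained by the sparse graphs that can be defined in it.

The right language for this question is that of (first-order) \emph{transductions}. A transduction copies the input graph a fixed number of times, colors it, redefines adjacency by a fixed formula, and takes an induced subgraph. A class is \emph{weakly sparse} if it excludes some biclique $K_{t,t}$ as a subgraph. We are interested in two questions.
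\begin{enumerate}
\item When can one transduce from a graph a sparse skeleton from which the graph can be recovered?
\item If a class has unbounded (linear) cliquewidth, is this witnessed by a weakly sparse class transducible from it?
\end{enumerate}

For the first question, Dreier, Gajarsk\'y, and Pilipczuk~\cite{DGP} proved that every monadically stable class with inherently linear neighborhood complexity can be transduced to and from a class of bounded expansion. Here \emph{monadically stable} means that the class does not transduce all half-graphs, so their theorem concerns graphs in which no long order is definable.

For the second question, Gajarsk\'y, Pilipczuk, and Toru\'nczyk~\cite[Conjectures 3 and 4]{GPT} proposed the following counterparts of two theorems of Robertson and Seymour~\cite{RS1,RS5}; see also the survey~\cite{survey}.

\begin{conjecture}\label{conj:trees}
Every class of unbounded linear cliquewidth transduces a class that contains a subdivision of every binary tree.
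\end{conjecture}

\begin{conjecture}\label{conj:walls}
Every class of unbounded cliquewidth transduces a class that contains a subdivision of every wall.
\end{conjecture}

Equivalently~\cite{BNOS}, linear cliquewidth and cliquewidth should be the \emph{dense analogues} of pathwidth and treewidth. For instance, a class should have bounded cliquewidth exactly when all weakly sparse classes transducible from it have bounded treewidth. The corresponding statement for shrubdepth and treedepth was proved by Ossona de Mendez, Pilipczuk, and Siebertz~\cite{OPS}. Boja\'nczyk and Ohlmann~\cite{BO} proved Conjecture~\ref{conj:trees} for classes of bounded cliquewidth, which reduced it to Conjecture~\ref{conj:walls}. Both conjectures hold for the classes treated in~\cite{DGP}, and Buffi\`ere et al.~\cite{BLNOS} established their versions for tree-ordered weakly sparse structures. If first-order logic is replaced by counting monadic second-order logic (CMSO), then Conjecture~\ref{conj:walls} becomes a theorem of Courcelle and Oum~\cite{CO}.

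\paragraph{Our contribution.}
We settle both conjectures. The first is true.

\begin{theorem}\label{thm:trees}
A graph class has unbounded linear cliquewidth if and only if it transduces a class that contains a subdivision of every binary tree.
\end{theorem}

The second is false, and it cannot be repaired by replacing walls with other sparse, or even monadically stable, obstructions.

\begin{theorem}\label{thm:walls}
There is a graph class $\Ee$ of bounded twin-width and unbounded cliquewidth such that every weakly sparse class transducible from $\Ee$ has bounded treewidth. Moreover, every monadically stable class transducible from $\Ee$ has bounded cliquewidth.
\end{theorem}

Theorem~\ref{thm:trees} follows from an answer to the first question in which linear orders are allowed. A \emph{chain order} is a partial order that is a disjoint union of linear orders.

\begin{theorem}\label{thm:sparsify}
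Let $\C$ be a graph class that does not transduce the class of all trees. Then there are $k\in\mathbb N$ and first-order interpretations $I,J$ with the following property. For every $G\in\C$ there is a structure $S(G)$ on $V(G)$, consisting of $k$ unary predicates, $k$ partial unary functions, and $k$ chain orders, such that $G=I(S(G))$ and $S(G)=J(G^+)$ for some coloring $G^+$ of $G$.
\end{theorem}

Replacing each chain order by its successor function gives a sparse skeleton of $G$, as in the opening example. This also restricts where Conjecture~\ref{conj:walls} can fail.

\begin{corollary}\label{cor:walls}
Every class of unbounded cliquewidth transduces the class of all trees, or a class that contains a subdivision of every wall.
\end{corollary}

\paragraph{Technical contribution.}
The main lemma of~\cite{DGP} partitions one side of a bipartite graph so that each part lies in a neighborhood and each neighborhood meets boundedly many parts. Its proof uses stability and linear neighborhood complexity. We obtain such partitions in every class that does not transduce all trees, by a different argument based on the following statement.

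\begin{mainlemma}[simplified version of Lemma~\ref{lem:main}]
Let $\C$ be a class of bipartite graphs that does not transduce all trees. There is $c$ such that for every $(A,B,E)\in\C$, the side $A$ can be partitioned into $c$ layers with the following property. For each $x\in A$, the vertices of the layer of $x$ that have a common neighbor with $x$ are dominated by at most $c$ vertices of $B$.
\end{mainlemma}

The scheme of covering a graph by simpler pieces of bounded overlap and recursing comes from~\cite{GPT,DGP}. Our inner induction, on the sizes of an excluded matching and an excluded co-matching, is inspired by work of Atminas~\cite{Atminas} on decomposing bipartite graphs into chain graphs. Excluded trees were used for sparsification in the stable setting by Gajarsk\'y and McCarty~\cite{GM}. We do not use the result of~\cite{BO}.

\paragraph{Organization.}
Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelims} collects standard tools. We prove the main lemma in Section~\ref{sec:main}. Theorems~\ref{thm:trees} and~\ref{thm:sparsify} and Corollary~\ref{cor:walls} are proved in Section~\ref{sec:sparsify}. Section~\ref{sec:counter} proves Theorem~\ref{thm:walls} and is independent of Sections~\ref{sec:main} and~\ref{sec:sparsify}.

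\section{Technical overview}\label{sec:overview}

\paragraph{Main lemma.}
We repeatedly remove all vertices whose remaining second neighborhood has a small dominating set. If $x$ survives a round, then by duality its second neighborhood carries a probability distribution in which every neighborhood has tiny measure. If $x$ survives many rounds, then sampling from these distributions grows a large tree from $x$. The only unwanted adjacencies in it go to ancestors, and a fixed formula can remove them.

\paragraph{Sparsification.}
We measure a vertex set by how deeply matchings and co-matchings can be nested inside it. This depth is bounded when trees are excluded, and we induct on it. Call sets of lower depth small; by induction and the main lemma, errors on small sets can be corrected. We arrange the neighborhoods into linearly ordered groups, so that up to small errors they grow along the order. Each group then matters only on its own zone of vertices, and there it splits into boundedly many pieces that exclude a smaller matching or a smaller co-matching. Adjacency is recovered by searching the order for the most recent change.

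\paragraph{The counterexample.}
A complete tree with a horizontal path through each level has large treewidth. We route these paths through the leaves, and represent the tree only implicitly, by a cograph on its leaves. CMSO can recover the inner nodes, so the cliquewidth is large. First-order logic cannot. We show that for any coloring, a bounded number of short detours suffices to descend from any node to a leaf through nodes whose subtrees all look alike. A weakly sparse definable graph has no edge between such subtrees. These descents therefore give small cuts at all positions and scales, and the cuts assemble into a decomposition of bounded width.

\section{Preliminaries}\label{sec:prelims}

\subsection{Trees and set systems}

Every node of a rooted tree counts as its own ancestor and descendant. A \emph{full subtree} of a complete tree is a complete subtree with the same root and the same height. Part (b) of the next lemma is a case of the Ramsey theorem for ultrametric spaces~\cite{NVT}.

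\begin{lemma}\label{lem:ramsey}
Let $T$ be the complete $B$-ary tree of height $d$.
\begin{enumerate}[(a),nosep]
\item If the leaves are colored with $1,\ldots,k$ and $B>b_1+\cdots+b_k$, then for some $i$ there is a full $(b_i+1)$-ary subtree all of whose leaves have color $i$.
\item If the pairs of leaves are colored with $k$ colors and $B$ is large in terms of $d,k,b$, then there is a full $b$-ary subtree in which the color of a pair depends only on the depth of its lowest common ancestor.
\end{enumerate}
\end{lemma}
\begin{proof}
Both parts go by induction on $d$. For (a), apply the statement below each child of the root; some color $i$ is obtained more than $b_i$ times.

For (b), consider two children of the root. Shrink the first subtree, color each leaf of the second by its vector of colors towards the first, and apply (a) to the second subtree and then to the first. Now all pairs between the two subtrees have one color. Do this for all pairs from a large set of children, apply the induction hypothesis below each of them, and select $b$ of them by Ramsey's theorem.
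\end{proof}

\begin{lemma}\label{lem:net}
For all $v\in\mathbb N$ and $\varepsilon>0$ there is $c$ such that the following holds for every system of subsets of a finite set $A$ that has VC-dimension at most $v$. Either $A$ is covered by at most $c$ members, or there is a probability distribution on $A$ in which every member has measure at most $\varepsilon$.
\end{lemma}
\begin{proof}
If there is no such distribution, the minimax theorem gives a distribution on the members that covers each element with probability more than $\varepsilon$. The dual system has VC-dimension less than $2^{v+1}$, so the $\varepsilon$-net theorem~\cite{HW} gives a cover of bounded size.
\end{proof}

\subsection{Logic}

A \emph{coloring} of a graph is an expansion by unary predicates. An \emph{interpretation} defines a new structure on the same universe by fixed first-order formulas. A \emph{transduction} takes a fixed number of copies of a graph, with a relation joining the copies of each vertex. It then colors the result arbitrarily with a fixed set of colors, applies a fixed interpretation, and outputs any induced subgraph. A class $\C$ \emph{transduces} $\mathcal D$ if one transduction produces every graph of $\mathcal D$ from some graph of $\C$. Transductions compose. MSO and CMSO transductions are defined in the same way using the stronger logics.

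The \emph{$q$-type} of a colored graph, possibly with a distinguished vertex, is the set of formulas of quantifier rank at most $q$ that it satisfies. We use Ehrenfeucht--Fra\"iss\'e games and Gaifman's locality theorem; see~\cite{Libkin}.

When a class $\C$ is fixed, all our constructions are carried out in every $G\in\C$ simultaneously, and \emph{bounded} means bounded independently of $G$. A relation, chosen on $V(G)$ for each $G\in\C$, is \emph{definable} if a single formula defines it in a suitable coloring of each $G$. In particular, any choice of boundedly many vertex sets is definable.

A \emph{definable family} is a family $(F_y)_{y\in Y}$ of subsets of $V(G)$, with $Y\subseteq V(G)$, for which the relation $x\in F_y$ is definable. Its \emph{overlap} is the largest number of indices $y$ with $x\in F_y$, over all vertices $x$. A partition is definable if its equivalence relation is. We index its parts by marked representatives.

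A relation is \emph{representable} if a single formula defines it from finitely many unary predicates, definable partial unary functions, and definable chain orders, without using adjacency. Representable relations are definable, and they are closed under first-order operations. Theorem~\ref{thm:sparsify} says that adjacency is representable.

\subsection{Graph classes}

We need only the following facts about width parameters.
\begin{enumerate}[(W1),nosep]
\item CMSO transductions preserve bounded cliquewidth, and MSO transductions preserve bounded linear cliquewidth~\cite{CE}.
\item Bounded treewidth implies bounded cliquewidth, and bounded pathwidth implies bounded linear cliquewidth. For weakly sparse classes both converses hold; see~\cite{GW,survey}.
\item A class has unbounded pathwidth (respectively, treewidth) if and only if its graphs contain as subgraphs a subdivision of every binary tree (respectively, wall)~\cite{RS1,RS5}.
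\item In a graph of treewidth $w$, every family of pairwise intersecting connected vertex sets can be hit by $w+1$ vertices~\cite{ST}.
\item Suppose the vertices of a graph are the leaves of a subcubic tree, and for each edge of the tree the graph edges across the corresponding cut have a vertex cover of size $k$. Then the treewidth is at most $3k$~\cite{Vatshelle}.
\end{enumerate}
A class has \emph{bounded twin-width}~\cite{BKTW} if in each of its graphs one can go from the partition into singletons to the trivial partition, merging two parts at a time, so that every part is always complete or anticomplete to all but boundedly many other parts. This property is preserved by transductions~\cite{BKTW}.

\section{Main lemma}\label{sec:main}

Throughout Sections~\ref{sec:main} and~\ref{sec:sparsify}, until the final proofs, we fix a class $\C$ that does not transduce the class of all trees. Every definable family then has bounded VC-dimension. Indeed, any graph can be drawn on a shattered set by marking one index for each edge.

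For a family $(F_y)$, the \emph{star} of a vertex $x$ is $\St(x)=\bigcup\{F_y : x\in F_y\}$.

\begin{lemma}\label{lem:main}
For every definable family $(F_y)$, the set $V(G)$ can be partitioned into boundedly many \emph{layers} so that for every layer $X$ and every $x\in X$, the set $\St(x)\cap X$ is covered by boundedly many members of the family.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:main}}

For $c\in\mathbb N$, put $X_0=V(G)$ and
\[X_{i+1}=\{x\in X_i : \St(x)\cap X_i\text{ is not covered by at most $c$ members}\}.\]
If for some $c$ and $d$ we have $X_d=\emptyset$ in all $G\in\C$, then the sets $X_i\setminus X_{i+1}$ are the required layers. Assume there are no such $c$ and $d$. We show that $\C$ transduces all trees.

\paragraph{Growing a tree.}
Let $T$ be the complete $B$-ary tree of height $d$, where $B\ge2$, and let $\varepsilon<|T|^{-2}$. Take $c$ from Lemma~\ref{lem:net}, and a graph $G\in\C$ with $X_d\ne\emptyset$. For each $x\in X_{i+1}$, fix a distribution $\mu_{x,i}$ on $\St(x)\cap X_i$ in which every member has measure at most $\varepsilon$.

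We assign a vertex $x_u\in X_{d-j}$ to each node $u$ of depth $j$. The root receives any vertex of $X_d$. If $u$ has depth $j<d$, then for each child $w$ of $u$ we independently draw $x_w$ from $\mu_{x_u,d-j-1}$. We also pick an index $y_w$, depending only on $x_u$ and $x_w$, with $x_u,x_w\in F_{y_w}$. Put
\[A_w=\{u\in T : x_u\in F_{y_w}\}.\]
If $u$ is not an ancestor of $w$, then $y_w$ is determined by the choices made outside the subtree of $u$. Conditioning on these choices shows that $u\in A_w$ has probability at most $\varepsilon$. By the union bound, there is an outcome in which for every non-root $w$,
\[A_w=\{w,\mathrm{parent}(w)\}\cup O_w,\]
where $O_w$ is a set of ancestors of the grandparent of $w$, and is empty if $w$ has depth $1$. The sets $A_w$ are distinct, and any two nodes are separated by one of them. Hence the $y_w$ are distinct, and so are the $x_u$.

\paragraph{Removing the sets $O_w$.}
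Color each leaf by listing, for all its non-root ancestors $w$, the depths that occur in $O_w$. The number of colors depends only on $d$. By Lemma~\ref{lem:ramsey}(a) we may pass to a full subtree, still of arbitrarily large degree, in which the set $D_j$ of depths occurring in $O_w$ depends only on the depth $j$ of $w$. Since $D_j\subseteq\{0,\ldots,j-2\}$, we can greedily color the depths with three colors so that, whenever $D_j\neq\emptyset$, the color of $j$ differs from those of $\max D_j$ and $\max D_j+1$. Give each $y_w$ the color of the depth of $w$.

Declare one child of every inner node to be \emph{spare}, and obtain $T'$ by deleting the subtrees of all spare nodes. Mark the vertices $x_u$ and, separately, the indices $y_w$ for $u,w\in T'$. For each $g\in T'$ of depth at most $d-2$, choose a child $z$ of the spare child of $g$, and mark $y_z$ as a \emph{dummy}. Then $A_z\cap T'=O_z$, and $O_z=O_w$ for every grandchild $w$ of $g$.

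Let $w\in T'$ have depth $j\ge1$. We claim that $O_w$ is the union of the sets $O_z$, over all dummies $y_z$ that have the color of $y_w$ and satisfy $O_z\subseteq A_w$. If $O_w\ne\emptyset$, then the dummy chosen for the grandparent of $w$ contributes all of $O_w$. Conversely, if $O_z\subseteq A_w$ contains $w$ or its parent, then the deepest node of $O_z$ has depth $j$ or $j-1$. In that case $y_z$ and $y_w$ have different colors. This proves the claim.

So a fixed formula defines $\{x_w,x_{\mathrm{parent}(w)}\}$ from $y_w$, and hence defines the edges of $T'$. Every tree is an induced subgraph of $T'$ for suitable $d$ and $B$, a contradiction.\qed

\subsection{Colorings and covers}

\begin{lemma}\label{lem:color}
A definable family of bounded overlap can be split into boundedly many subfamilies, each consisting of pairwise disjoint sets.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:main} to the dual family $F^*_x=\{y : x\in F_y\}$, whose members have bounded size. The star of $y$ in this family is $\{y' : F_y\cap F_{y'}\ne\emptyset\}$. So within each layer, the intersection graph of the original family has bounded degree. Color it greedily.
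\end{proof}

\begin{lemma}\label{lem:cover}
For every definable family $(F_y)$ there is a definable partition of $\bigcup_yF_y$ such that every part is contained in a member, and every member meets boundedly many parts.
\end{lemma}
\begin{proof}
Call two vertices \emph{close} if they lie in a common member. Apply Lemma~\ref{lem:main}, and for $x$ in a layer $X$ put $F'_x=\St(x)\cap X$. Each $F'_x$ is covered by boundedly many sets $F_y$. Apply Lemma~\ref{lem:main} again, to the family $(F'_x)$, and intersect the two partitions into layers with each other and with $\bigcup_y F_y$. For each resulting cell $Y$ and each $x\in Y$, the set
\[B(x)=\{x'\in Y : \text{some $z\in Y$ is close to both $x$ and $x'$}\}\]
lies in the star of $x$ for the family $(F'_x)$. It is therefore covered by a bounded number $c$ of sets $F_y$. We treat each cell $Y$ separately.

Let $M\subseteq Y$ be a maximal set in which no two distinct vertices are close. Every $B(x)$ contains at most $c$ elements of $M$. Thus the sets $\St(m)\cap Y$, for $m\in M$, cover $Y$ with overlap at most $c$. Split them by Lemma~\ref{lem:color}, and send $x\in Y$ to the element $f(x)\in M$ whose set contains $x$ and lies in the first possible subfamily. The function $f$ is definable.

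The fiber $f^{-1}(m)$ lies in $B(m)$, so it can be split into at most $c$ parts, each contained in a member. These are the parts of our partition. If $x\in F_y\cap Y$, then $f(F_y\cap Y)\subseteq B(x)\cap M$. So $F_y$ meets at most $c^2$ parts in $Y$.
\end{proof}

By a \emph{norm} we mean a monotone, subadditive function $\|\cdot\|$ from the subsets of $V(G)$ to $\mathbb N\cup\{\infty\}$ with $\|\emptyset\|=0$.

\begin{lemma}\label{lem:trim}
Let $\|\cdot\|$ be a norm, and let $(F_y)$ be a definable family for which $\|F_y\cap F_{y'}\|$ is bounded over all $y\ne y'$. Then there is a definable family of subsets $F'_y\subseteq F_y$ that has bounded overlap and for which $\|F_y\setminus F'_y\|$ is bounded.
\end{lemma}
\begin{proof}
Let $k$ bound the norms of the intersections. Take the layers of Lemma~\ref{lem:main}, with stars covered by $c$ members. Let $F'_y$ be the union of the sets $F_y\cap X$ over those layers $X$ for which $\|F_y\cap X\|>ck$. Then $\|F_y\setminus F'_y\|$ is bounded. The family is definable, since the layers retained for $y$ can be recorded in colors of $y$.

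Let $x\in X$, and fix at most $c$ indices whose members cover $\St(x)\cap X$. If $x\in F_y$ and $y$ is not among them, then $\|F_y\cap X\|\le ck$, so $x\notin F'_y$. Hence the overlap is at most $c$.
\end{proof}

\section{Sparsification}\label{sec:sparsify}

Let $E$ be the adjacency relation. In a pair $(x,y)$ we call $x$ the \emph{row} and $y$ the \emph{column}, and we write $N(y)=\{x : (x,y)\in E\}$. We identify a family $(S_y)$ with the relation $\{(x,y):x\in S_y\}$.

\subsection{Patterns}

Sets of rows $Q_1,\ldots,Q_s$ and columns $y_1,\ldots,y_s$ form an \emph{$s$-matching} if $Q_i\subseteq N(y_i)$ for all $i$, and $Q_i\cap N(y_j)=\emptyset$ for all $i\ne j$. They form an \emph{$s$-co-matching} if the same holds with each $N(y_j)$ replaced by its complement.

A \emph{$(0,\ell)$-pattern} is a set consisting of one row. An \emph{$(r+1,\ell)$-pattern} is a union of $(r,\ell)$-patterns $Q_1,\ldots,Q_\ell$ that form an $\ell$-matching or an $\ell$-co-matching with some columns. So an $(r,\ell)$-pattern has $\ell^r$ rows, which correspond to the leaves of a complete $\ell$-ary tree of height $r$. Put
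\[\|S\|_r=\sup\{\ell\ge1 : S\text{ contains an $(r,\ell)$-pattern}\},\qquad \|\emptyset\|_r=0.\]
Note that $\|S\|_0=\infty$ for every nonempty $S$. A full subtree of a pattern gives a pattern, so by Lemma~\ref{lem:ramsey}(a) each $\|\cdot\|_r$ is a norm. For fixed $r$ and $\ell$, the condition $\|S\|_r\ge\ell$ is first-order.

\begin{lemma}\label{lem:depth}
There is $r$ such that $\|V(G)\|_r$ is bounded.
\end{lemma}
\begin{proof}
Suppose that $(r,\ell)$-patterns occur in $\C$ for all $r$ and $\ell$. Given $d$ and $b\ge4$, take $r$ large in terms of $d$, and $\ell$ large in terms of $r$ and $b$. View an $(r,\ell)$-pattern as an ordered tree whose leaves are rows. Each non-root node $u$ has a column $y_u$, which has one adjacency to all leaves below $u$ and the opposite adjacency to all leaves below the siblings of $u$.

Color a pair of leaves by recording the adjacency of each of them to the columns of all non-root ancestors of the other. By Lemma~\ref{lem:ramsey}(b), pass to a full $b$-ary subtree with the following property. For a leaf $x$ not below $u$, whether $x\in N(y_u)$ depends only on the depth $j$ of $u$, the depth $i-1$ of the lowest common ancestor of $x$ and $u$, and the side of $u$ on which $x$ lies. By Ramsey's theorem there is a set $D$ of $d$ positive depths such that for $i\le j$ in $D$, the answer depends only on the side and on whether $i=j$.

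At each node whose children have depth outside $D$, keep only one child. The root and the nodes with depth in $D$ now form a complete $b$-ary tree of height $d$. Write $V_u$ for the set of remaining rows below $u$. After complementing the relation if necessary, the neighborhood of $y_u$ among these rows is
\[V_u\cup O_p,\qquad\text{where $p$ is the parent of $u$.}\]
Here $O_p$ is empty, or is the set of all rows to the left of $V_p$, or to its right, or on both sides. The same case applies to all $p$.

In the first case the sets $V_u$ form a definable family. In the other cases, choose a spare child of each inner node and delete the rows below it, keeping its column. The spare column at a remaining node $p$ now has neighborhood $O_p$. If $O_p$ comprises both sides, its complement is $V_p$. If $O_p$ is the left side, then the neighborhoods of spare columns are initial segments. For each remaining $u$ that is not the first remaining child of its parent $p$, the largest of these segments contained in $N(y_u)$ is $O_p$. Subtracting it defines $V_u$. The right side is symmetric.

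In every case, a fixed formula defines the sets $V_u$ for all nodes of a complete $(b-2)$-ary tree of height $d-1$. The cover relation of inclusion between these sets is that tree. So $\C$ transduces all trees, a contradiction.
\end{proof}

\subsection{Blocks}

Call a relation $S$ \emph{settled} if it is contained in a representable relation $\widehat S$ for which $E\cap\widehat S$ is representable. Subsets and finite unions of settled relations are settled. We want to show that $V(G)\times V(G)$ is settled.

A \emph{block system} is a family of \emph{blocks} $Z_a\times W_a$, where $(Z_a)$ and $(W_a)$ are definable families of bounded overlap. We call it settled if the union of its blocks is settled. By Lemma~\ref{lem:color}, a block system splits into boundedly many \emph{disjoint} systems, in which the sets $Z_a$ are pairwise disjoint and so are the sets $W_a$. The union of a disjoint system is representable, using the two functions that send $Z_a$ and $W_a$ to $a$. If we partition both sides of each of its blocks arbitrarily into boundedly many sets, then the resulting smaller blocks form boundedly many block systems, because the partitions can be recorded in colors.

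\begin{lemma}\label{lem:blocks}
For every $r$, each block system in which $\|Z_a\|_r$ is bounded is settled.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:blocks}}

We use induction on $r$. For $r=0$ all blocks are empty. Assume the lemma for $r$, and write $\|\cdot\|$ for $\|\cdot\|_r$. A definable family is \emph{small} if its members have bounded norm.

\begin{claim}\label{cl:small}
Every small family $(S_y)$ is settled.
\end{claim}
\begin{proof}
Take the partition given by Lemma~\ref{lem:cover}. Its parts have bounded norm. For a part $P$, let $W_P=\{y : S_y\cap P\ne\emptyset\}$. The family $(W_P)$ has bounded overlap, so the blocks $P\times W_P$ form a block system. It is settled by the induction hypothesis, and its union contains $(S_y)$.
\end{proof}

A block $Z\times W$ \emph{has an $s$-matching of size $\ell$} if there is an $s$-matching with columns in $W$ and with sets $Q_i\subseteq Z$ of norm at least $\ell$. We use the same terminology for co-matchings. If $\|Z\|_{r+1}<t$, then the block has neither a $t$-matching nor a $t$-co-matching of size $t$. So the next claim completes the induction on $r$.

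\begin{claim}\label{cl:st}
Let $s,t,\ell\ge1$. If no block of a block system has an $s$-matching or a $t$-co-matching of size $\ell$, then the system is settled.
\end{claim}
\begin{proof}
We use induction on $s+t$, for all $\ell$ and all systems at once. We may assume that the system is disjoint. Let $B$ be its union. If $s=1$, then $S=B\cap E$ is small. If $t=1$, then $S=B\setminus E$ is small. In either case Claim~\ref{cl:small} provides $\widehat S$, and $E$ is constant on $B\setminus\widehat S$. Hence $E\cap B$ is representable.

Now let $s,t\ge2$ and $L=(s+t)\ell$. We describe the construction in one block $Z\times W$; it is performed in all blocks simultaneously. From now on $N(y)$ stands for $N(y)\cap Z$. For $y,y'\in W$ put
\[\delta(y,y')=\|N(y)\setminus N(y')\|.\]
This function satisfies the triangle inequality. Write $y\prec y'$ if $\delta(y,y')<L$ and $\delta(y',y)\ge10L$. Call $y$ and $y'$ \emph{tied} if neither $y\prec y'$ nor $y'\prec y$. Being tied is definable, reflexive, and symmetric. Let $W(v)$ be the set of columns tied with $v\in W$.

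\medskip\noindent\emph{Step 1: The columns tied with a fixed column are simpler.}
We show that $W(v)$ can be partitioned into boundedly many sets $W'$ such that
\begin{equation}\label{eq:progress}
\begin{aligned}
&(Z\setminus N(v))\times W'\text{ has no $(s-1)$-matching of size $10L$, and}\\
&N(v)\times W'\text{ has no $(t-1)$-co-matching of size $10L$.}
\end{aligned}
\end{equation}
The columns $y$ for which both $\delta(y,v)$ and $\delta(v,y)$ are less than $10L$ form one such set. Let $A$ consist of the other columns of $W(v)$. For $y\in A$, both values are at least $L$.

For each $(r,\ell)$-pattern $Q\subseteq N(v)$, consider the set $\{y\in A : Q\cap N(y)=\emptyset\}$. These sets are intersections of $\ell^r$ sets from a system of bounded VC-dimension, so they also form a system of bounded VC-dimension. Apply Lemma~\ref{lem:net} to it with a fixed $\varepsilon<t^{-2}2^{-L^r}$.

Suppose that we obtain a distribution on $A$. Draw $y_1,\ldots,y_t$ from it independently, and choose an $(r,L)$-pattern $P_i\subseteq N(v)\setminus N(y_i)$ depending only on $y_i$. Each $P_i$ has $2^{L^r}$ subsets. So with positive probability, $\|P_i\setminus N(y_j)\|<\ell$ for all $i\ne j$. By subadditivity, the sets $P_i\cap\bigcap_{j\ne i}N(y_j)$ then have norm at least $\ell$. They form a $t$-co-matching with $y_1,\ldots,y_t$, a contradiction.

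Thus there are boundedly many $(r,\ell)$-patterns $Q\subseteq N(v)$ such that each $N(y)$, for $y\in A$, is disjoint from one of them. The complementary argument, which uses the absence of an $s$-matching, gives boundedly many $(r,\ell)$-patterns $Q'\subseteq Z\setminus N(v)$ such that each of these $N(y)$ contains one of them. Partition $A$ according to a choice of $Q$ and $Q'$. For a resulting part $W'$, an $(s-1)$-matching as in~\eqref{eq:progress} would extend by $(Q,v)$ to an $s$-matching of size $\ell$ in $Z\times W$. Likewise, a $(t-1)$-co-matching would extend by $(Q',v)$. This proves~\eqref{eq:progress}.

\medskip\noindent\emph{Step 2: Ordering the columns.}
Apply Lemma~\ref{lem:cover} to the family $(W(v))$, and call the resulting parts \emph{groups}. For a group $P$, let $P^+\supseteq P$ be the set of columns tied with some member of $P$. We have $y\in P^+$ exactly when $W(y)$ meets $P$, so the family $(P^+)$ has bounded overlap. By Lemma~\ref{lem:color}, we can color the groups with boundedly many colors so that there are no ties between distinct groups of the same color. Fix a color, and let $U$ be the union of the groups of this color in $W$. It suffices to settle the blocks $Z\times U$.

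For $y,y'\in U$, write $y<y'$ in either of two cases:
\begin{itemize}[nosep]
\item they lie in different groups and $y\prec y'$; or
\item they lie in the same group and $y\prec z\prec y'$ for some $z\in U$ from another group.
\end{itemize}
By the triangle inequality,
\begin{equation}\label{eq:order}
y<y'\quad\Longrightarrow\quad \delta(y,y')<2L\ \text{ and }\ \delta(y',y)\ge9L.
\end{equation}
Hence $<$ has no cycle of length at most $3$. If neither $y<y'$ nor $y'<y$, then $y$ and $y'$ lie in one group and are related by $\prec$ in the same way to every column of $U$ outside this group. They are then related by $<$ in the same way to every column of $U$. It follows that incomparability under $<$ is an equivalence relation whose classes are linearly ordered, say $U_1<\cdots<U_m$. Each $U_i$ lies in a group, and so in some $W(v)$.

Mark a representative $y_i\in U_i$ of each class. The function that sends $U_i$ to $y_i$ is definable. The order on the representatives, taken over all blocks, is a definable chain order.

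\medskip\noindent\emph{Step 3: Settling the changes.}
Put $N_0=\emptyset$, $N_i=N(y_i)$ for $1\le i\le m$, and $N_{m+1}=Z$. The \emph{zone} of $U_i$ is $Z_i=N_{i+1}\setminus N_{i-1}$. If $j\ge i+2$, then $Z_i\cap Z_j\subseteq N_{i+1}\setminus N_{j-1}$, and this set has norm less than $2L$ by~\eqref{eq:order}. Zones from different blocks are disjoint. Apply Lemma~\ref{lem:trim} separately to the zones with odd and with even index. We obtain a definable family of sets $Z'_i\subseteq Z_i$ that has bounded overlap and for which $\|Z_i\setminus Z'_i\|$ is bounded.

The blocks $Z'_i\times U_i$ form a block system. Split it into disjoint systems, and then split each block as in Step~1, using a column $v$ with $U_i\subseteq W(v)$. This gives boundedly many systems, each satisfying the hypothesis of the claim for $(s-1,t,10L)$ or for $(s,t-1,10L)$. By induction they are settled.

For $y\in U_i$, let $S_y=N(y)\mathbin{\triangle}N_{i-1}$. Then
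\[S_y\subseteq Z'_i\ \cup\ (Z_i\setminus Z'_i)\ \cup\ (N_{i-1}\setminus N(y))\ \cup\ (N(y)\setminus N_{i+1}).\]
We have just settled the first term. The other three are small families, the last two by~\eqref{eq:order}, so Claim~\ref{cl:small} applies to them. Therefore $(S_y)$ is settled. Let $\widehat S$ witness this.

\medskip\noindent\emph{Step 4: Recovering adjacency.}
Let $x\in Z$ and $y\in U_i$, and consider the sequence $y,y_{i-1},y_{i-2},\ldots,y_1$. If a term $z$ satisfies $(x,z)\notin\widehat S$, then $x$ has the same adjacency to $z$ as to the next term, or is non-adjacent to $z$ if $z$ is the last term. Hence $(x,y)\in E$ if and only if some term $z$ has $(x,z)\in\widehat S$, and the first such term has $(x,z)\in E\cap\widehat S$. This is a first-order condition in $\widehat S$, $E\cap\widehat S$, and the function and chain order from Step~2. So the restriction of $E$ to the blocks $Z\times U$ is representable.
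\end{proof}

\subsection{Proofs of Theorems~\ref{thm:sparsify} and~\ref{thm:trees}, and of Corollary~\ref{cor:walls}}

\begin{proof}[Proof of Theorem~\ref{thm:sparsify}]
By Lemmas~\ref{lem:depth} and~\ref{lem:blocks}, the single block $V(G)\times V(G)$ is settled. So $E$ is representable. Let $S(G)$ consist of the predicates, functions, and chain orders that represent it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees} and Corollary~\ref{cor:walls}]
By (W1)--(W3), a class of bounded linear cliquewidth does not transduce subdivisions of all binary trees. For the remaining assertions we may assume that $\C$ does not transduce all trees, so Theorem~\ref{thm:sparsify} applies.

Let $f_1,\ldots,f_{2k}$ be the functions of $S(G)$ together with the successor functions of its chain orders. Let $H(G)$ be the simple graph on $V(G)$ that joins each $x$ to the vertices $f_i(x)\ne x$. One transduction produces all subgraphs of $H(G)$ from $G$: for each $i$, it marks those $x$ whose edge to $f_i(x)$ is to be kept.

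Suppose that the graphs $H(G)$ have bounded pathwidth (respectively, treewidth). Form $H'(G)$ from the vertex set $V(G)$ by joining $x$ to $f_i(x)$ through two new vertices, whenever $f_i(x)$ is defined. Its width exceeds that of $H(G)$ by at most $2$. Color each new vertex by $i$ and by its position on its path. Then an MSO transduction recovers the functions $f_i$, obtains the chain orders as transitive closures, guesses the unary predicates, and applies $I$ to produce $G$. By (W1) and (W2), $\C$ has bounded linear cliquewidth (respectively, cliquewidth).

So if $\C$ has unbounded linear cliquewidth (respectively, cliquewidth), then the graphs $H(G)$ have unbounded pathwidth (respectively, treewidth). By (W3), their subgraphs include a subdivision of every binary tree (respectively, wall).
\end{proof}

\section{Unbounded cliquewidth without walls}\label{sec:counter}

\subsection{The definition of $\Ee$}

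Let $T_h$ be the tree of words of length at most $h$ over $\{0,1,2,3\}$. We order the nodes of each depth lexicographically. For a node $u$, let $V_u$ be the set of leaves below $u$, and let $m(u)$ be the leaf $u11\cdots1$.

Let $C_h$ be the graph on the leaves in which two words are adjacent if, at the first position where they differ, their digits have different parity. For an inner node $u$, the graph $C_h[V_u]$ is obtained from a $4$-cycle by substituting the graphs $C_h[V_{ui}]$ for its vertices. Each $V_u$ is a \emph{module}: every vertex outside it is complete or anticomplete to it. The graph $C_h$ is a cograph with a binary cotree, and the sets $V_u$ are exactly its nonempty modules that induce connected subgraphs.

Let $v<v'$ be consecutive nodes of the same depth that are not siblings. Thus $v$ ends in $3$ and $v'$ ends in $0$. We call $\{m(v),m(v')\}$ a \emph{link} of \emph{depth} $|v|$. Deleting the trailing $1$s of $m(v)$ or $m(v')$ recovers the node, so the links form a matching $M_h$. We will use the following observation:
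\begin{equation}\label{eq:shallow}
\text{if a link of depth at most $|u|$ has an end in $V_u$, then this end is $m(u)$.}
\end{equation}
Let $G_h$ be obtained from $C_h$ by joining the ends of each link by a new path with $h$ internal vertices. We put $\Ee=\{G_h : h\ge1\}$.

\subsection{$\Ee$ has bounded twin-width and unbounded cliquewidth}

\begin{lemma}\label{lem:tww}
$\Ee$ has bounded twin-width.
\end{lemma}
\begin{proof}
First merge the internal vertices of each new path, one at a time along the path. For a node $u$, let $L_u$ be the set of internal vertices of the paths whose left end lies in $V_u$. Let $\mathcal P_j$ consist of the nonempty sets $V_u$ and $L_u$ with $|u|=j$. We have reached $\mathcal P_h$.

A link of depth greater than $j$ has its ends below equal or consecutive nodes of depth $j$. Together with~\eqref{eq:shallow}, this shows that each part of $\mathcal P_j$ is complete or anticomplete to all but at most three others. Each part of $\mathcal P_{j-1}$ is a union of at most four parts of $\mathcal P_j$, so the number of exceptions stays bounded while we merge from $\mathcal P_j$ to $\mathcal P_{j-1}$. Finally, $\mathcal P_0$ has at most two parts.
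\end{proof}

The next proof recovers the tree by modular counting, as is done for general laminar families in~\cite{CGKKK}.

\begin{lemma}\label{lem:cw}
$\Ee$ has unbounded cliquewidth.
\end{lemma}
\begin{proof}
Let $\Gamma_h$ be the tree $T_h$ with the links added as edges. These graphs are weakly sparse. By (W1) and (W2), it suffices to show that a CMSO transduction produces $\Gamma_h$ from $G_h$, and that the graphs $\Gamma_h$ have unbounded treewidth.

Let $w(u)$ be the number of digits of $u$ that differ from $1$, taken modulo $3$. Then $\sum_iw(ui)=w(u)$, so $\sum_{x\in V_u}w(x)=w(u)$. Mark the leaves and color them by $w$. The sets $V_u$ are MSO-definable as the connected modules of $C_h$, so CMSO can compute $w(u)$. It can therefore recognize $u1$, the only child of $u$ with the same value, and define $m(u)$. Mark also the leaves $m(u0)$, and represent the inner node $u$ by a copy of the leaf $x=m(u0)$. We recover $u$ from $x$ as the parent of the highest node $v$ with $m(v)=x$. This defines $T_h$. The links are defined by connectivity through the new paths.

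Now let $h\ge2k$. For $k\le j<2k$, let $R_j$ contain, for every node $u$ of depth $j$, the node $u$ and the tree paths from $u0$ to $m(u0)$ and from $u3$ to $m(u3)$. The links of depth $j+1$ make $R_j$ connected in $\Gamma_h$. A node lies in at most two sets $R_j$: one determined by its depth, and one by the position of its last digit other than $1$. Take $k$ disjoint tree paths $P_1,\ldots,P_k$, each descending from depth $k$ to a leaf. Every $P_i$ meets every $R_j$, so the sets $P_i\cup R_j$ are connected and pairwise intersecting. A set that hits all of them meets every $P_i$ or every $R_j$, and so has at least $k/2$ elements. By (W4), the treewidth of $\Gamma_h$ is at least $k/2-1$.
\end{proof}

\subsection{Sparse graphs definable in $C_h$}\label{sec:quiet}

In this subsection, $R$ is a $K_{t,t}$-free graph on the leaves, defined by a formula of quantifier rank $q$ in a coloring of $C_h$. Here \emph{bounded} means bounded in terms of $q$, $t$, and the number of colors. Let $C[u]$ be the colored graph induced by $V_u$. Since $V_u$ is a module, an Ehrenfeucht--Fra\"iss\'e game gives the following.
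\begin{itemize}
\item[$(\ast)$] If $(C[u],x)$ and $(C[u],x')$ have the same $q$-type, then $x$ and $x'$ have the same $R$-neighbors outside $V_u$.
\end{itemize}

\begin{lemma}\label{lem:leave}
For every node $u$, the edges of $R$ with exactly one end in $V_u$ have a vertex cover of bounded size.
\end{lemma}
\begin{proof}
By $(\ast)$, $V_u$ splits into boundedly many classes, each with a common neighborhood outside $V_u$. For each class, either the class or this neighborhood has fewer than $t$ vertices.
\end{proof}

An inner node is \emph{quiet} if no edge of $R$ joins leaves below two different children of it. A step from a node $u$ to a child is \emph{free} if $u$ is quiet and the child is $u1$.

\begin{lemma}\label{lem:descent}
There is a bounded $K$ such that from every node one can descend to a leaf using at most $K$ steps that are not free.
\end{lemma}
\begin{proof}
Put $n=2^q$ and $D=(q+1)n+t+1$. For $0\le p\le q+1$, call a node $u$ of height at least $D$ \emph{$p$-uniform} if the graphs $C[v]$ have the same $p$-type for all descendants $v$ of $u$ at distance at most $D-pn$. Every such node is $0$-uniform.

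\medskip\noindent\emph{A $(q+1)$-uniform node $u$ is quiet.}
Let $v$ be a child of $u$ and let $x\in V_v$. The graph $C[v]$ arises from the vertex-transitive graph $C_t$ by substituting $4^t$ graphs of the same $(q+1)$-type. One of them contains $x$, and each of them has a vertex $x'$ with the same $q$-type as $x$ has in its own graph. For all these $x'$, the $q$-types of $(C[v],x)$ and $(C[v],x')$ agree. So each $q$-type realized in $C[v]$ is realized at least $t$ times. By $(\ast)$, an edge of $R$ between two children of $u$ would yield a $K_{t,t}$.

\medskip\noindent\emph{A potential.}
Let $p\le q$ and let $\tau$ be the $p$-type of a colored graph. Given a colored graph with a distinguished vertex, substitute it for one vertex of a $4$-cycle, and substitute graphs of type $\tau$ for the other three. This induces a map $\sigma_\tau$ on $p$-types with a distinguished vertex. By symmetry, the map does not depend on the chosen vertex of the cycle. Moreover,
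\begin{equation}\label{eq:aperiodic}
\sigma_\tau^{n+1}=\sigma_\tau^{n}.
\end{equation}
Indeed, iterating the operation with a fixed graph of type $\tau$ adds a sequence of identical pieces. The adjacency between two different pieces, or between a piece and the original graph, depends only on the vertex in the outer piece. Duplicator wins the $p$-round game on linear orders of lengths $n$ and $n+1$, and can follow this strategy on the pieces.

Let $\Sigma_p(v)$ be the set of $p$-types of $(C[v],x)$ for $x\in V_v$. This set and the $(p+1)$-type of $C[v]$ determine each other. With $\tau$ the $p$-type of $C[v]$, put
\[\Theta_p(v)=\sigma_\tau^n(\Sigma_p(v)),\qquad \pi(v)=\bigl(|\Theta_0(v)|,\ldots,|\Theta_q(v)|\bigr).\]
The potential $\pi$ takes boundedly many values, which we order lexicographically. If $u$ is $(q+1)$-uniform, then $\pi(u1)=\pi(u)$.

Suppose that $u$ has height at least $D$ and is not $(q+1)$-uniform. We claim that some descendant $w$ at distance at most $D$ has $\pi(w)<\pi(u)$. Choose $p\le q$ such that $u$ is $p$-uniform but not $(p+1)$-uniform. Let $\tau$ be the common $p$-type, and let $\Delta=D-pn$. For every descendant $v$ of $u$ at distance less than $\Delta$, we have
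\[\Sigma_p(v)=\bigcup_{i=0}^3\sigma_\tau(\Sigma_p(vi)),\qquad\text{and so, by~\eqref{eq:aperiodic},}\qquad \Theta_p(v)=\bigcup_{i=0}^3\Theta_p(vi).\]
Hence $\Theta_p(w)\subseteq\Theta_p(u)$ for all descendants $w$ at distance at most $\Delta$. Suppose equality holds for all of them. Iterating the first identity $n$ times gives $\Sigma_p(v)=\Theta_p(u)$ for every descendant $v$ at distance at most $\Delta-n$. Then $u$ is $(p+1)$-uniform, a contradiction. So some such $w$ has $|\Theta_p(w)|<|\Theta_p(u)|$. The earlier coordinates of $\pi(w)$ and $\pi(u)$ agree, as they are determined by $\tau$. This proves the claim.

\medskip\noindent\emph{The descent.}
At a $(q+1)$-uniform node, take the free step. At any other node of height at least $D$, move in at most $D$ steps to a descendant of smaller potential. Once the height is less than $D$, finish arbitrarily. The potential never increases, so moves of the second kind occur a bounded number of times.
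\end{proof}

\begin{lemma}\label{lem:tw}
The graph $R\cup M_h$ has bounded treewidth.
\end{lemma}
\begin{proof}
For each node $u$ choose a leaf $\gamma(u)\in V_u$ that is reached by a descent as in Lemma~\ref{lem:descent}. We choose from the root downwards, and put $\gamma(v)=\gamma(u)$ for the child $v$ of $u$ with $\gamma(u)\in V_v$.

For each $j$, cut the ordered set of leaves immediately after each $\gamma(u)$ with $|u|=j$. Let $\mathcal I_j$ be the resulting partition into intervals. Then $\mathcal I_0$ has at most two intervals, $\mathcal I_h$ consists of singletons, and $\mathcal I_{j+1}$ refines $\mathcal I_j$. An interval $A\in\mathcal I_j$ has the form $(\gamma(u),\gamma(u')]\subseteq V_u\cup V_{u'}$ for consecutive nodes $u,u'$ of depth $j$. (The first and last intervals involve just one node and are treated in the same way.) In particular, $A$ splits into at most nine intervals of $\mathcal I_{j+1}$. We show that the edges leaving $A$ have a vertex cover of bounded size.

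An edge of $R$ that leaves $A$ either leaves $V_u$ or $V_{u'}$, or lies inside one of these sets, say $V_u$, and crosses the cut after $\gamma(u)$. In the latter case, the lowest common ancestor of its ends is a node on the descent from $u$ to $\gamma(u)$ that is not quiet. There are at most $K$ such nodes, and the edge leaves $V_v$ for a child $v$ of one of them. So Lemma~\ref{lem:leave}, applied to at most $8K+2$ nodes, covers all edges of $R$ that leave $A$.

By~\eqref{eq:shallow}, at most two links of depth at most $j$ have an end in $A$. Consider a link $\{m(v),m(v')\}$ of depth $i>j$ that leaves $A$. It crosses one of the two cuts, say $m(v)\le\gamma(u)<m(v')$. Then $\gamma(u)\in V_v\cup V_{v'}$, so the $i$th digit of $\gamma(u)$ is $3$ or $0$. The corresponding step of the descent from $u$ is not free, and it determines the link. Hence at most $2K+2$ links leave $A$.

Arrange the intervals into a tree by refinement, and make it binary by grouping siblings. Each cut of the resulting tree separates a union of at most nine intervals from the rest. Now (W5) applies.
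\end{proof}

\subsection{Proof of Theorem~\ref{thm:walls}}

Fix a transduction and a number $t$, and let $H$ be a $K_{t,t}$-free graph produced from $G_h$. We bound the treewidth of $H$ independently of $h$. We use twice the following observation about the quotient of a graph by a partition into parts of bounded size. If the graph excludes a fixed biclique, then so does the quotient, by the bipartite Ramsey theorem. If the quotient has bounded treewidth, then so does the graph.

\paragraph{Removing the copies.}
Restore the deleted vertices as isolated vertices, and identify all copies of each vertex of $G_h$. By the observation, after increasing $t$ we may assume that $V(H)=V(G_h)$ and that $H$ is defined by a fixed formula $\psi(x,y)$ in a coloring of $G_h$.

\paragraph{Removing the paths.}
By Gaifman's theorem, on this colored graph $\psi$ is equivalent to a formula of bounded quantifier rank that is evaluated in the union of the balls of radius $\rho$ around $x$ and $y$, where $\rho$ depends only on $\psi$. In particular, the vertices have boundedly many \emph{local types}, and for $x,y$ at distance more than $2\rho+1$, their local types determine whether $xy\in E(H)$. We may assume $h\ge6\rho+3$, since otherwise $H$ has bounded size.

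For a leaf $x$, let $P_x$ consist of $x$ and, if $x$ belongs to a link, the first $2\rho+1$ internal vertices of its path. Call the vertices outside these sets \emph{far}. Let $R$ be the graph on the leaves that joins distinct $x$ and $y$ when $H$ has an edge between $P_x$ and $P_y$. By the observation, $R$ excludes a fixed biclique.

The balls of radius $\rho$ around vertices that are not far lie in the subgraph induced by the vertices at distance at most $3\rho+1$ from the leaves. This subgraph is $C_h$ with separate pendant paths of length $3\rho+1$. The presence and the colors of each pendant path can be recorded in colors of its leaf. Hence $R$ is defined by a formula of bounded quantifier rank in a coloring of $C_h$ with boundedly many colors. By Lemma~\ref{lem:tw}, $R\cup M_h$ has bounded treewidth.

Classify the vertices by their local type and by whether they are far. Delete from $H$ every class with fewer than $t(4\rho+4)$ vertices; this removes boundedly many vertices. A far vertex has only $4\rho+3$ vertices within distance $2\rho+1$, all of them internal to its own path. Suppose a remaining edge joins a far vertex $x$ to a vertex $y$ at distance more than $2\rho+1$. Choose $t$ vertices from the class of $x$, and then $t$ vertices from the class of $y$ at distance more than $2\rho+1$ from all of them. They form a $K_{t,t}$ in $H$, which is impossible.

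Divide the far vertices of each path into segments, each with between $2\rho+1$ and $4\rho+1$ vertices. These segments and the sets $P_x$ partition $V(G_h)$ into parts of bounded size. By the preceding paragraph, the quotient of what remains of $H$ is a subgraph of the union of $R$ with a subdivision of $M_h$. This union has bounded treewidth, and therefore so does $H$.

\paragraph{Conclusion.}
We have shown that every weakly sparse class transducible from $\Ee$ has bounded treewidth. Lemmas~\ref{lem:tww} and~\ref{lem:cw} give the assertions about twin-width and cliquewidth. Finally, let $\mathcal D$ be a monadically stable class transducible from $\Ee$. Then $\mathcal D$ has bounded twin-width. Every monadically stable class of bounded twin-width can be transduced to and from a weakly sparse class~\cite{GPT,DGP}. For $\mathcal D$, this weakly sparse class is transducible from $\Ee$, so it has bounded treewidth. By (W1) and (W2), $\mathcal D$ has bounded cliquewidth.\qed

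\end{document}
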